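\documentclass[reqno,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mino}[thm]{Minoration}
\newtheorem*{note}{Note}

\def\kk{\Bbbk}
\def\Af{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\T{\mathcal{T}}
\def\Aut{{\sf Aut}}
\def\SL{{\sf SL}}
\def\PSL{{\sf PSL}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Free retracts of automorphism groups]{Free retracts of automorphism groups of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an affine variety of dimension at least $3$ with a principal open subset $S\times\Af^2$, in any characteristic. We construct a retraction of $\Aut(X)$ onto a free group of infinite rank, which kills all algebraic subgroups and all automorphisms of degree below a given bound. In characteristic zero we deduce that for $n\ge4$ the group $\Aut(\Af^n)$ is not normally generated by the stabilizers of the non-constant polynomials of bounded degree.
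\end{abstract}

\section{Introduction}

By the theorem of Jung and van der Kulk, the automorphisms of the affine plane are generated by the affine maps and by the maps fixing a variable. Shestakov and Umirbaev \cite{SU} proved that $\Af^3$ has wild automorphisms in characteristic zero. Kuroda \cite{Ku} recently extended this to characteristic $p\ge7$, and records the case of dimension $n\geq 4$ as open. Lamy and V\'en\'ereau \cite{LV} found wild automorphisms on the quadric $\SL_2(\mathbb C)$. They proposed this threefold as a testing ground for a more geometric argument, valid in any characteristic.

These proofs analyze the tame group, whose geometry is by now well understood \cite{BFL,LP}. They say little about the full group, and the wild examples they treat belong to actions of the additive group. So one might hope to recover a generation theorem by allowing more generators: all algebraic subgroups, as in the exponential generators conjecture \cite{vdE} and in \cite[Question 9.2.4]{FK}, or all automorphisms preserving a simple enough function. Algebraic subgroups do generate the identity component $\Aut^\circ(X)$ when $X$ is rigid or semirigid in characteristic zero \cite{Pe}.

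We show that these enlargements are not sufficient, for a reason which has nothing to do with the global geometry of the variety. Suppose only that $\dim X\ge3$ and that some principal open subset of $X$ is a product $S\times\Af^2$. Singularities, units, canonical class and characteristic are arbitrary. Then explicit commutators generate a free group of infinite rank in $\Aut^\circ(X)$ which is a retract of $\Aut(X)$, and we have good control on the kernel of the retraction (Theorem \ref{thm:main}). Applying this to a well chosen cylinder in the affine space we obtain:

\begin{thm}\label{thm:An}
Over an algebraically closed field of characteristic zero, let $n\ge4$ and $D\ge1$. There is a homomorphism from $\Aut(\Af^n)$ onto a free group of infinite rank whose kernel contains all algebraic subgroups, all automorphisms of degree at most $D$, and every automorphism that fixes a non-constant polynomial of degree at most $D$.
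\end{thm}

The idea is to work with pluricanonical forms instead of functions. We join a degree function to its image under an automorphism, and we watch this path from the Bass--Serre tree of each fibration in planes. An inequality for Wronskians shows that certain edges can be crossed in only one tree at a time. The crossings therefore spell a word in a free group.

Section \ref{sec:def} contains the definitions and the statement of the main result. In Section \ref{sec:wr} we prove the inequality, and in Section \ref{sec:proof} the main result. Section \ref{sec:ex} treats $\SL_2$, other homogeneous varieties, and Theorem \ref{thm:An}.

We do not obtain generators for $\Aut(\SL_2)$. We also do not know whether the bound on the degree of the fixed polynomial can be removed from Theorem \ref{thm:An}.

\begin{note}
Homomorphisms that count passages through complicated fibrations were introduced for higher Cremona groups by Blanc, Lamy and Zimmermann \cite{BLZ}, using the Sarkisov program; see \cite{BSY} for free quotients and \cite{LS} for a motivic approach. We borrow this point of view, but none of those results. Our Wronskian inequality is a higher order relative of the Jacobian estimate behind the parachute of \cite{SU,LV}. The convex function of \S\ref{sec:convex} is modelled on the transforms of \cite{BC,WN}. Clearing denominators by high congruences is a classical device, used for automorphisms in \cite{BEW}.
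\end{note}

\section{Cylinders, forms and trees}\label{sec:def}

\subsection{Plane cylinders}

The ground field $\kk$ is algebraically closed. Let $X$ be an irreducible affine variety of dimension $n=d+2\ge3$, with ring of functions $B$. We identify $\Aut(X)$ with the automorphism group of the algebra $B$. We fix generators of $B$. A function has \textbf{degree at most $D$} if it is a polynomial of degree at most $D$ in these generators, and an automorphism has degree at most $D$ if the images of the generators do.

A \textbf{plane cylinder} is a non-empty principal open subset $X_f\simeq S\times\Af^2$. We fix one, and write
$$B_f=\kk[S][x,y],\qquad K=\kk(S),\qquad R=B\cap K.$$
Being a unit of $B_f$, the function $f$ lies in $R$, and $\kk[S]=R_f$. We may assume that:
\begin{enumerate}[(a)]
\item some $t_1,\dots,t_d\in R$ define an \'etale morphism $S\to\Af^d$;
\item $x,y\in B$;
\item $b(x+fT_1,y+fT_2)\in B[T_1,T_2]$ for all $b\in B$.
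\end{enumerate}
Indeed (a) is obtained by shrinking $S$, then (b) by multiplying $x,y$ by a power of $f$. Condition (c) needs to be checked only on generators, and holds once $f$ is replaced by a power.

\subsection{A commutator}\label{sec:comm}

Fix $\xi\in\kk\smallsetminus\{0,1\}$. For a positive integer $M$ invertible in $\kk$, put
$$A=\prod_{i=1}^d t_i(t_i^M-1),\qquad A'=t_1^M-\xi,\qquad P=fAA',$$
$$F=x,\qquad G=x^2+P^{10}y,\qquad U=(fA)^{10},\qquad V=(fA')^{10},$$
and define successively
\begin{equation}\label{eq:comm}
G_1=G+VF^3,\quad F_1=F+UG_1^2,\quad G_2=G_1-VF_1^3,\quad F_2=F_1-UG_2^2.
\end{equation}
Let $\sigma_M$ be the $K$-automorphism of $K[x,y]=K[F,G]$ sending $(F,G)$ to $(F_2,G_2)$.

\begin{lem}\label{lem:sigma}
The map $\sigma_M$ restricts to an element of $\Aut^\circ(X)$.
\end{lem}

\begin{proof}
It is an automorphism of $R[F,G]$, congruent to the identity modulo $UV=f^{10}P^{10}$. Since $y=(G-F^2)/P^{10}$, both $\sigma_M$ and its inverse move $x$ and $y$ by elements of $fB$. By (c) they preserve $B$. Replacing $U$ by $sU$, with $s\in\kk$, we get an algebraic family joining $\sigma_M$ to the identity.
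\end{proof}

\subsection{Degrees of forms}

Let $\tilde X$ be the normalization of $X$, and $\B_m$ the space of regular $m$-canonical forms on its smooth locus. The group $\Aut(X)$ acts on the ring $\B=\bigoplus_{m\ge0}\B_m$. By a \textbf{form} of weight $m$ we mean a non-zero element of $\B_m$. For instance
$$\omega=dt_1\wedge\dots\wedge dt_d\wedge dx\wedge dy$$
is a form, and every form can be written $h\omega^m$ with $h\in\kk[S][x,y]$.

Let $v$ be a divisorial valuation of $\kk(X)$. Take \'etale coordinates $z_1,\dots,z_n$ at the generic point of the divisor, with $v(z_1)=1$. For rational pluricanonical forms we set
$$\deg_v\Bigl(h\,\bigl(\tfrac{dz_1}{z_1}\wedge dz_2\wedge\dots\wedge dz_n\bigr)^m\Bigr)=-v(h).$$
Fix a normal projective compactification $\bar X$ of $\tilde X$. Let $\mu_0$ be the maximum of the $\deg_v$, where $v$ runs over the components of $\bar X\smallsetminus\tilde X$ and the divisor at infinity of $S\times\mathbb P^2$. The latter gives
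$$\mu_0(h\omega^m)\ge\deg_{x,y}h+2m.$$
In particular $\mu_0$ is positive on all forms other than the constants.

We put $(g\mu_0)(\eta)=\mu_0(g^{-1}\eta)$. Let $\D$ be the set of finite maxima $\max_i a_i\,g_i\mu_0$, with $a_i>0$ real and $g_i\in\Aut(X)$. Every $\mu\in\D$ satisfies $\mu(\eta\eta')\le\mu(\eta)+\mu(\eta')$. Inequalities between elements of $\D$ are always meant on forms.

\begin{lem}\label{lem:compare}
\begin{enumerate}[$(i)$]
\item For $\mu\in\D$ and $v$ divisorial, there is a constant $C$ such that $\deg_v\le C\mu$ on forms. In particular any two elements of $\D$ are within a constant factor of each other.
\item There is a constant $C_0$ with the following property. If $\eta,\eta'$ are forms of the same weight, and $\eta'/\eta\in\kk^*\bigl(t^M/(t^M-1)\bigr)^N$ for some $t\in\kk(X)\smallsetminus\kk$, then
$$MN\le C_0\max\{g\mu_0(\eta),\,g\mu_0(\eta')\}\quad\text{for all }g\in\Aut(X).$$
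\end{enumerate}
\end{lem}

\begin{proof}
Choose an effective ample Cartier divisor $L$ on $\bar X$, larger than the positive part of $\dv\omega$ plus twice the boundary. A form $\eta=h\omega^m$ has poles only along the boundary, of order at most $\mu_0(\eta)+m\le2\mu_0(\eta)$. Hence $\dv h+\mu_0(\eta)L\ge0$. It follows that $\deg_v\eta\le v(L)\mu_0(\eta)+m\deg_v\omega$. This proves $(i)$ for $\mu_0$, hence for its translates and for all $\mu\in\D$.

For $(ii)$ we may assume $g=1$. Let $a$ be the maximum in the statement. The zero divisor of $\eta'/\eta$ is a non-zero multiple of $MN$, and is contained in an effective divisor linearly equivalent to $aL$. So we can take $C_0=L^n$.
\end{proof}

\subsection{The tree of a base}

A \textbf{base} is a subfield $K'=gK$ of $\kk(X)$, with $g\in\Aut(X)$. It is algebraically closed in $\kk(X)$. Thus a base which contains a transcendence basis of another base is equal to it.

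The ring $K'B$ is a polynomial ring in two variables over $K'$. To each pair of variables $(\phi,\psi)$ we attach a \textbf{frame} $\langle\phi,\psi\rangle=K'+K'\phi+K'\psi$ and a \textbf{line} $\langle\phi\rangle=K'+K'\phi$. We join a frame $o$ and a line $p$ by an edge $(o,p)$ when $p\subset o$. The theorem of Jung and van der Kulk, in its amalgamated product form (see \cite[Chapter 5]{vdE}), says that the resulting graph $\T(K')$ is a tree. The group $\Aut(X)$ acts on the disjoint union of these trees.

A form can be written $\eta=h\,(g\omega)^m$, with $h\in K'B$ determined by $\eta$ and $K'$ up to a factor in $K'^*$. For $o=\langle\phi,\psi\rangle$ and $p=\langle\phi\rangle$, we denote by $\deg_o\eta$ the degree of $h$ in $\phi,\psi$, and by $\mult_{o,p}\eta$ the multiplicity of the factor $\phi$ in its top homogeneous part. Both are additive on products.

\begin{lem}\label{lem:tree}
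Let $o,o'$ be frames at distance $2l>0$, and let $p$ be the neighbor of $o$ in the direction of $o'$. If $\mult_{o,p}\eta\le\frac12\deg_o\eta$, then $\deg_{o'}\eta\ge(5/4)^l\deg_o\eta$.
\end{lem}

\begin{proof}
Suppose first that $o=\langle\phi,\psi\rangle$ and $o'=\langle\phi,\psi+u(\phi)\rangle$, with $q=\deg u\ge2$. Factor $h=c(\phi)\prod_r(\psi-\gamma_r)$ over an algebraic closure of $K'((1/\phi))$, to which we extend the degree in $\phi$. Then
$$e:=\deg_o\eta=\deg c+\sum_r\max(1,\deg\gamma_r),$$
and exactly $e-\mult_{o,p}\eta$ roots have degree at most $1$. The same formulas hold at $o'$ for the roots $\gamma_r+u$.

At least $e/2$ roots $\gamma_r$ have degree at most $1$, and each contributes $q-1$ more at $o'$ than at $o$. Only the roots of degree $q$ can contribute less. There are at most $e/4$ of them, and each loses at most $q-1$. So $\deg_{o'}\eta\ge5e/4$.

Moreover at most $e/4$ of the $\gamma_r+u$ have degree at most $1$. Hence $\mult_{o',p'}\eta\le e/4\le\frac12\deg_{o'}\eta$ for every neighbor $p'\ne p$ of $o'$, and we can iterate.
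\end{proof}

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $X$ be an irreducible affine variety of dimension at least $3$ with a plane cylinder, and let $D\ge1$. Let $\FF$ be the free group on letters $a_1,a_2,\dots$ There are integers $M_1<M_2<\cdots$ and a homomorphism $\chi\colon\Aut(X)\to\FF$ such that $\chi(\sigma_{M_i})=a_i$ for all $i$, and whose kernel contains:
\begin{enumerate}[$(i)$]
\item every algebraic subgroup;
\item every automorphism of degree at most $D$;
\item every automorphism fixing a function of degree at most $D$ that lies in no base.
\end{enumerate}
In particular the $\sigma_{M_i}$ freely generate a subgroup of $\Aut^\circ(X)$ which is a retract of $\Aut(X)$.
\end{thm}

\section{The Wronskian}\label{sec:wr}

In this section we fix $\mu\in\D$ and $M$, and keep the notation of \S\ref{sec:comm}. We write $\partial^{[\beta]}$ for Hasse derivatives, that is, for Taylor coefficients.

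\subsection{Leading terms}

Order the monomials in $F,G$ by total degree, and then by degree in $G$. A form $\eta$ of weight $m$ has a leading term $\lt\eta=\lambda F^iG^j$, with $\lambda\in K^*\omega^m$.

\begin{lem}\label{lem:coef}
If $\lt\eta=\lambda(FG)^j$, then $\lambda P^{9j}$ is a form. Moreover $\mu(\lambda P^{9j})\le\mu(\eta)+Cj$, where $C$ does not depend on $\eta$.
\end{lem}

\begin{proof}
Write $\eta=h\omega^m$. By (c), the translations $(x+af,y+bf)$ with $a,b\in\kk$ are automorphisms of $X$, and they fix $\omega$. As $\kk$ is infinite, $f^{|\beta|}(\partial_{x,y}^{[\beta]}h)\omega^m\in\B$ for all $\beta$. The polynomial $h$ has degree at most $4j$ in $x,y$, and by Taylor's formula its coefficients are $\kk[x,y]$-linear combinations of its Hasse derivatives. Hence $f^{4j}\eta\in\mathcal R[x,y]$, where $\mathcal R=\B\cap K[\omega]$.

Since $x^2=G-P^{10}y$, the elements $x^\epsilon G^by^c$ with $\epsilon\in\{0,1\}$ span $\mathcal R[x,y]$ over $\mathcal R$. Their leading terms $\pm P^{-10c}F^{\epsilon+2c}G^b$ involve distinct monomials. So $\lambda f^{4j}P^{10\lfloor j/2\rfloor}\in\mathcal R$, which gives the first assertion.

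We have $\lambda=(\partial_{F,G}^{[j,j]}h)\omega^m$. So for the second assertion it suffices to find, for each divisorial $v$, a constant $c$ such that $v(\partial_{F,G}^{[\beta]}h)\ge v(h)-c|\beta|$ for all $h$ and $\beta$. For a single rational function such a constant exists, by expansion of a quotient of polynomials.

The ring $\mathcal O_v$ is a localization of a finitely generated algebra, and we include a uniformizer $z$ among the generators. For $c$ large, the substitution $(F,G)\mapsto(F+z^cT_1,G+z^cT_2)$ sends each generator $u$ into $u+z^2\mathcal O_v[[T_1,T_2]]$. It then sends units of $\mathcal O_v$ to units of $\mathcal O_v[[T_1,T_2]]$, and $z$ to $z$ times a unit. So it sends any $h$ into $z^{v(h)}\mathcal O_v[[T_1,T_2]]$, as required.
\end{proof}

\subsection{Wronskians}

Consider $r=\binom{e+n}{n}$ forms $\eta_\alpha=h_\alpha\omega^m$ of the same weight. For a separating transcendence basis $z_1,\dots,z_n$ of $\kk(X)$, put $dz=dz_1\wedge\dots\wedge dz_n$ and
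$$\Wr(\eta_\alpha)=\det\bigl(\partial_z^{[\beta]}h_\alpha\bigr)_{|\beta|\le e,\ \alpha}\ \omega^{mr}\,(dz)^{re/(n+1)}.$$
This is the exterior product of the $e$-jets of the $\eta_\alpha$ in the bundle of principal parts. So it does not depend on $z$, nor on the rational trivialization $\omega$, and it belongs to $\B$. We claim that
\begin{equation}\label{eq:wr}
\mu(\Wr(\eta_\alpha))\le\sum_\alpha\mu(\eta_\alpha).
\end{equation}
It is enough to check this for each $\deg_v$. We compute with the coordinates and the trivialization $dz/z_1$ that define $\deg_v$. Replacing $dz$ by $dz/z_1$ in the last factor amounts to multiplying the row $\beta$ by $z_1^{\beta_1}$. The operators $z_1^{\beta_1}\partial_z^{[\beta]}$ do not decrease $v$, and \eqref{eq:wr} follows.

\subsection{A convex function}\label{sec:convex}

Let $\Gamma$ be the group of terms $uF^iG^j\omega^m$, with $u\in K^*$ and $i,j,m\in\mathbb Z$, modulo $\kk^*$. It is torsion free. We write it additively and denote classes by brackets. For $\gamma\in\Gamma\otimes\mathbb Q$ put
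$$\Phi(\gamma)=\inf\bigl\{\mu(\eta)/k\ ;\ k\ge1,\ \eta\text{ a form},\ [\lt\eta]=k\gamma\bigr\}\in[0,+\infty].$$
Taking products and powers of forms, we see that $\Phi$ is subadditive and positively homogeneous, and that the integer $k$ may be taken as divisible as we wish.

\begin{lem}\label{lem:simplex}
Let $z_1,\dots,z_d\in R$ be a separating transcendence basis of $K$, and put $z_{n-1}=F$, $z_n=G$. For $\gamma\in\Gamma\otimes\mathbb Q$ and $\varepsilon>0$ rational,
$$(n+1)\,\Phi\Bigl(\gamma+\frac{\varepsilon}{n+1}[dz]\Bigr)\le\Phi(\gamma)+\sum_{i=1}^n\Phi(\gamma+\varepsilon[z_i]).$$
\end{lem}

\begin{proof}
We may assume that the right hand side is finite. Choose $k$, with $l=k\varepsilon$ an integer, and forms $b_0,\dots,b_n$ with $[\lt b_0]=k\gamma$ and $[\lt b_i]=k\gamma+l[z_i]$, such that the $\mu(b_i)/k$ are as close as we wish to the corresponding values of $\Phi$.

Let $N$ be large and $e=Nl$. For $\alpha\in\mathbb N^n$ with $|\alpha|\le e$, write $\alpha_i=lq_i+r_i$ with $0\le r_i<l$, and set
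$$\eta_\alpha=b_0^{\,N-\sum q_i}\prod_{i=1}^n b_i^{\,q_i}z_i^{\,r_i}.$$
Up to a scalar, $\lt\eta_\alpha=(\lt b_0)^Nz^\alpha$. The matrix $(\partial_z^{[\beta]}z^\alpha)$ is unitriangular, so the Wronskian of these leading terms is a non-zero scalar times $(\lt b_0)^{Nr}(dz)^{re/(n+1)}$. This is also the leading term of $\Wr(\eta_\alpha)$, because the operators $F^{\beta_{n-1}}G^{\beta_n}\partial_z^{[\beta]}$ preserve each space $KF^iG^j$. Its class is
$$Nrk\Bigl(\gamma+\frac\varepsilon{n+1}[dz]\Bigr).$$

The average of each $\alpha_i$ is $e/(n+1)$. So the average exponent of each of $b_0,\dots,b_n$ is $N/(n+1)+O(1)$, and \eqref{eq:wr} gives
$$\frac{\mu(\Wr(\eta_\alpha))}{Nrk}\le\frac1{n+1}\sum_{i=0}^n\frac{\mu(b_i)}k+O(1/N).$$
We conclude by letting $N$ go to infinity.
\end{proof}

This inequality allows us to trade the factors $FG$ of a leading term for differentials, without increasing the degree.

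\begin{pro}\label{pro:descent}
Let $b$ be a form with $\lt b=\lambda(FG)^j$ and $j>0$. There exist $N\ge1$ and forms $\eta_0,\dots,\eta_d$ of the same weight such that
$$\mu(\eta_i)\le\frac{2N\mu(b)}j\quad(0\le i\le d),\qquad
\frac{\eta_i}{\eta_0}\in\kk^*\Bigl(\frac{t_i^M}{t_i^M-1}\Bigr)^N\quad(1\le i\le d).$$
\end{pro}

\begin{proof}
Let $\theta_0=dz/(z_1\cdots z_n)$ for $z=(t_1,\dots,t_d,F,G)$. For $1\le i\le d$, define $\theta_i$ in the same way, with $t_i^M-1$ in place of $t_i$. Thus
$$FG\,\theta_0=\frac{P^{10}\omega}{t_1\cdots t_d},\qquad\frac{\theta_i}{\theta_0}=\frac{Mt_i^M}{t_i^M-1}.$$
By the definition of $P$, each $\zeta_i=FG\,\theta_i/P^9$ is a form. Using Lemma \ref{lem:coef}, we see that all members of the finite list
$$\lt b,\quad\lambda P^{9j},\quad\zeta_i,\quad F,\quad G,\quad P,\quad t_i,\quad t_i^M-1$$
are leading terms of forms. Their classes generate a cone $\mathcal C$, which we view inside its real linear span. This span contains the $[\theta_i]$. The sum $s$ of the classes in the list is interior to $\mathcal C$.

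The function $\Phi$ is finite and convex on the rational points of $\mathcal C$. So it extends to a locally Lipschitz convex function on the interior. By continuity, Lemma \ref{lem:simplex} holds at every real interior point for $\varepsilon$ small. At a point where $\Phi$ is differentiable, the terms of first order in $\varepsilon$ give
$$d\Phi([\theta_i])=d\Phi\bigl([dz]-[z_1]-\dots-[z_n]\bigr)\le0.$$
This holds almost everywhere, so $\Phi$ is non-increasing in the direction $[\theta_i]$ throughout the interior of $\mathcal C$.

Now $[\lt b]+j[\theta_i]=[\lambda P^{9j}]+j[\zeta_i]$ lies in $\mathcal C$. For rational $\varepsilon>0$ we obtain
$$\Phi([\lt b]+j[\theta_i]+\varepsilon s)\le\Phi([\lt b]+\varepsilon s)\le\mu(b)+\varepsilon\Phi(s).$$
So there are an integer $k$, with $k\varepsilon\in\mathbb N$, and forms $b_0,\dots,b_d$ such that
$$[\lt b_i]=k([\lt b]+j[\theta_i]+\varepsilon s),\qquad\mu(b_i)\le k(\mu(b)+\varepsilon\Phi(s)+\varepsilon).$$
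We have $\lt b_i=\lambda_i(FG)^l$, with $l=k\varepsilon(j+1)$ and $\lambda_i/\lambda_0\in\kk^*(\theta_i/\theta_0)^{jk}$. By Lemma \ref{lem:coef} the $\eta_i=\lambda_iP^{9l}$ are forms, and $\mu(\eta_i)\le\mu(b_i)+Cl$. Since $\mu(b)>0$, this is at most $2k\mu(b)$ if $\varepsilon$ was chosen small enough. Take $N=jk$.
\end{proof}

\subsection{The minoration}

The \textbf{rate} of a frame $o$ of any base is
$$\rho_\mu(o)=\sup\frac{\deg_o\eta}{\mu(\eta)},$$
where $\eta$ runs over the non-constant forms. It is finite by Lemma \ref{lem:compare}$(i)$, applied to the line at infinity of the frame. Observe that
\begin{equation}\label{eq:rate}
\rho_\mu(o)\ge1/\mu(u)\quad\text{for every $u\in B$ outside the base of $o$.}
\end{equation}
A non-constant form $\eta$ is \textbf{efficient} at $o$ if $\deg_o\eta\ge\frac1{10}\rho_\mu(o)\mu(\eta)$.

A \textbf{wall of type $M$} is a translate under $\Aut(X)$ of the edge $w_M=(\langle F,G\rangle,\langle F\rangle)$. A wall $(o,p)$ is \textbf{critical} for $\mu$ if some form $b$, efficient at $o$, satisfies $\mult_{o,p}b=\frac12\deg_ob$.

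\begin{mino}\label{mino}
Let $(o,p)$ be a wall of type $M$ which is critical for $\mu$.
\begin{enumerate}[$(i)$]
\item Every frame $o'$ of another base satisfies $\rho_\mu(o')\ge\frac M{40}\rho_\mu(o)$.
\item If $\mu\ge\frac12g\mu_0$ for some $g\in\Aut(X)$, then every $u\in B$ outside the base of $o$ satisfies $\mu(u)\ge M/(80C_0)$.
\end{enumerate}
\end{mino}

\begin{proof}
By equivariance we may assume that the wall is $w_M$. The condition on $b$ means that $\lt b=\lambda(FG)^j$, with $j>0$ and $\mu(b)\le20j/\rho_\mu(o)$. The forms given by Proposition \ref{pro:descent} then satisfy
$$\mu(\eta_i)\le40N/\rho_\mu(o).$$

$(i)$ Some $t_i$ does not belong to the base $K'$ of $o'$. Write it as a reduced fraction $u/u'$ in the polynomial ring $K'B$. Up to a scalar, $\eta_i/\eta_0$ is the reduced fraction $u^{MN}/(u^M-u'^M)^N$, whose numerator or denominator has degree at least $MN$ at $o'$. So $\deg_{o'}\eta_0$ or $\deg_{o'}\eta_i$ is at least $MN$.

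$(ii)$ Lemma \ref{lem:compare}$(ii)$ gives $MN\le80C_0N/\rho_\mu(o)$. Combine this with \eqref{eq:rate}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Choice of the walls}\label{sec:choice}

Let $D_0$ be an upper bound for $\mu_0$ on the $t_i$ and on the functions of degree at most $D$. Let $r_0$ be the number of components of $\{f=0\}$ in $\tilde X$. Denote by $\nu(M)$ and $\nu'(M)$ the numbers of components of $\{A=0\}$ and $\{A'=0\}$ in $S$. Both tend to infinity with $M$, because $t_1$ omits only finitely many values on $S$. By (a), these two hypersurfaces have no common component.

We choose $M_1<M_2<\cdots$, invertible in $\kk$, such that
$$M_1>\max(100,\,80C_0D_0),\qquad\nu(M_i)>r_0,\qquad\nu'(M_i)>r_0,$$
and such that $\nu+\nu'$ increases by more than $r_0$ at each step. From now on a wall is a wall of one of the types $M_i$.

\begin{lem}\label{lem:walls}
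A wall has only one type. For $M=M_i$, the only wall on the path
$$\langle F\rangle,\ \langle F,G_1\rangle,\ \langle G_1\rangle,\ \langle F_1,G_1\rangle,\ \langle F_1\rangle,\ \langle F_1,G_2\rangle,\ \langle G_2\rangle,\ \langle F_2,G_2\rangle,\ \langle F_2\rangle$$
is the last edge, which is $\sigma_M(w_M)$.
\end{lem}

\begin{proof}
An automorphism sending an edge of $\T(K)$ into $\T(K)$ preserves $K$. So it permutes the vertical prime divisors of $\tilde X$, by which we mean those whose valuation is non-trivial on $K$. They are the $Z\times\Af^2$, for $Z$ a prime divisor of $S$, and at most $r_0$ others.

For a line $p=\langle\phi\rangle$ and a vertical divisor $E$, let $\kappa\subset\kk(E)$ be the residue field of $K(\phi)$. Let $\iota(p,E)$ be the degree over $\kappa$ of its algebraic closure in $\kk(E)$. The numbers
$$N(p)=\#\{E\,;\ \iota(p,E)\ge2\},\qquad N_q(o)=\#\{E\,;\ \iota(p,E)\ge q\text{ for some }p\subset o\}$$
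are invariant under the stabilizer of $K$.

Suppose that $E=Z\times\Af^2$, and that $\phi$ is regular along $E$, with restriction $\bar\phi\notin\kk(Z)$. Then $\kappa=\kk(Z)(\bar\phi)$. So $\iota=1$ if $\bar\phi$ is a variable of $\kk(Z)[x,y]$, and $\iota=q$ if $\bar\phi$ is a polynomial of degree $q$ in $x$. When $AA'$ does not vanish on $Z$, the pair $(F,G)$ restricts to a pair of variables. Otherwise \eqref{eq:comm} gives the following restrictions:
$$\begin{array}{c|ccccc}
&F&G&G_1&F_1&G_2\\\hline
A=0,\ V\ne0&x&x^2&x^2+Vx^3&x&x^2\\
A'=0,\ U\ne0&x&x^2&x^2&x+Ux^4&x^2
\end{array}$$

Any line in $\langle F,G\rangle$ can be written $\langle aF+bG\rangle$, with $a,b$ regular along $Z$ and not both zero on $Z$. So $w_M=(o,p)$ satisfies
$$N(p)\le r_0,\qquad N_3(o)\le r_0,\qquad0\le N_2(o)-\nu(M)-\nu'(M)\le r_0.$$
The last inequalities separate the types. The table shows that $N_3(\langle F,G_1\rangle)>r_0$, which excludes the first edge of the path. It also shows that $N>r_0$ for the lines $\langle G_1\rangle$, $\langle F_1\rangle$, $\langle G_2\rangle$, which excludes the next six edges.
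\end{proof}

Given two vertices $s,s'$ of the same tree, we define $[s,s']\in\FF$ by following a path from $s$ to $s'$. We write $a_i$ each time we cross a wall of type $M_i$ from its frame to its line, and $a_i^{-1}$ for a crossing in the other direction. This word does not depend on the path, is invariant under $\Aut(X)$, and satisfies $[s,s'][s',s'']=[s,s'']$. With $p_0=\langle x\rangle$, Lemma \ref{lem:walls} reads
\begin{equation}\label{eq:letter}
[p_0,\sigma_{M_i}p_0]=a_i.
\end{equation}

\subsection{Orientation of the walls}

We say that a base is \textbf{critical} for $\mu$ if its tree contains a critical wall. Two elements $\mu,\mu'\in\D$ are \textbf{close} if $\frac12\mu\le\mu'\le2\mu$.

Suppose that the wall $(o,p)$ is not critical for $\mu$. Then $\mult_{o,p}-\frac12\deg_o$ has the same strict sign on all efficient forms. Indeed a product of efficient forms is efficient, and if two of them had opposite signs, a product of suitable powers would make the wall critical. We orient the wall towards $p$ if the sign is positive, and towards $o$ otherwise. If $K'$ is not critical, a \textbf{sink} is a vertex of $\T(K')$ towards which all the walls of this tree point.

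\begin{lem}\label{lem:sink}
\begin{enumerate}[$(i)$]
\item If $K'$ is not critical for $\mu$, then it has a sink, and any two sinks satisfy $[s,s']=1$.
\item If $\mu,\mu'$ are close and $K'$ is critical for neither, then they have the same sinks in $\T(K')$.
\item If $\mu,\mu'$ are close, $K'$ is critical for $\mu$ and $K''$ is critical for $\mu'$, then $K'=K''$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Suppose that a wall $(o,p)$ points away from a frame $o'$, at distance $2l>0$ from $o$. Whatever the orientation, the efficient forms have multiplicity less than $\frac12\deg_o$ along the neighbor of $o$ leading to $o'$. By Lemma \ref{lem:tree},
\begin{equation}\label{eq:away}
\rho_\mu(o')\ge(5/4)^l\rho_\mu(o).
\end{equation}
Hence two walls with distinct frames cannot point away from each other. Neither can two walls with the same frame, since two multiplicities cannot both exceed half the degree.

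Fix a frame $o'$. By what precedes, any two walls pointing away from $o'$ lie on a common segment starting at $o'$. Some generator of $B$ is outside $K'$, so by \eqref{eq:rate} the rates are bounded from below. By \eqref{eq:away} these walls are at bounded distance from $o'$, so they are finite in number. If there are none, $o'$ is a sink. Otherwise the head of the farthest one is a sink, again because no two walls point away from each other. Finally, no wall can separate two sinks.

$(ii)$ A form with $\deg_o\eta\ge\frac12\rho_\mu(o)\mu(\eta)>0$ is efficient for both $\mu$ and $\mu'$, so the orientations agree.

$(iii)$ Otherwise, let $o$ and $o'$ be the frames of two critical walls, for $\mu$ and $\mu'$ respectively. Minoration \ref{mino}$(i)$ gives the contradiction
$$\rho_\mu(o')\ge\tfrac52\rho_\mu(o)\ge\tfrac54\rho_{\mu'}(o)\ge\tfrac{25}8\rho_{\mu'}(o')\ge\tfrac{25}{16}\rho_\mu(o').\qedhere$$
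\end{proof}

\subsection{The homomorphism}

For each $\mu\in\D$ and each base $K'$ choose a vertex $s(\mu,K')$ of $\T(K')$, with the only constraint that it be a sink when $K'$ is not critical. For close $\mu,\mu'$ put
$$c(\mu,\mu')=\prod_{K'}\,[s(\mu,K'),s(\mu',K')].$$
By Lemma \ref{lem:sink} at most one factor is non-trivial. If $\mu,\mu',\mu''$ are pairwise close, a single base accounts for all three pairs, so
\begin{equation}\label{eq:cocycle}
c(\mu,\mu')\,c(\mu',\mu'')=c(\mu,\mu'').
\end{equation}

Three arbitrary elements of $\D$ span a triangle
$$\max(\tau\mu,\tau'\mu',\tau''\mu''),\qquad\tau,\tau',\tau''\ge0,\quad\tau+\tau'+\tau''=1,$$
where terms with coefficient zero are omitted. By Lemma \ref{lem:compare}$(i)$ there is $\varepsilon>0$ such that parameters at distance less than $\varepsilon$ give close elements. We define $c(\mu,\mu')$ in general as the ordered product along a fine subdivision of the segment from $\mu$ to $\mu'$. By \eqref{eq:cocycle} the result does not depend on the subdivision. Cutting a triangle into small triangles, we see that \eqref{eq:cocycle} holds for all triples.

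If neither $\mu$ nor $\mu'$ has a critical base, then $c(\mu,\mu')$ does not depend on the choice of the vertices $s(\cdot,K')$, because a change at an intermediate point cancels in the two adjacent factors. In this case we thus have $c(g\mu,g\mu')=c(\mu,\mu')$ for all $g\in\Aut(X)$.

Any $\mu$ on the segment from $\mu_0$ to $g\mu_0$ is at least $\frac12\mu_0$ or at least $\frac12g\mu_0$. So Minoration \ref{mino}$(ii)$ and the choice of $M_1$ give, for such a $\mu$:
\begin{equation}\label{eq:small}
\text{a critical base contains every $u\in B$ with $\mu_0(u)\le D_0$ and $\mu_0(g^{-1}u)\le D_0$.}
\end{equation}
No base contains all the generators of $B$. Taking $g=1$, we see that $\mu_0$ has no critical base, and the same is then true for its translates. Therefore
$$\chi_0(g)=c(\mu_0,g\mu_0)$$
defines a homomorphism from $\Aut(X)$ to $\FF$.

\subsection{End of the proof}

The identity component of a linear algebraic group is generated by copies of $\kk^*$ and $(\kk,+)$, which are divisible or torsion. A free group has no non-trivial divisible or torsion subgroup. So $\chi_0$ kills every algebraic subgroup.

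If $g^{-1}$ has degree at most $D$, then \eqref{eq:small} applies to all the generators of $B$. If $g$ fixes a function of degree at most $D$ lying in no base, then \eqref{eq:small} applies to this function. In both cases no base is critical along the segment, and $\chi_0(g)=1$.

Finally let $g=\sigma_{M_i}$. It fixes $t_1,\dots,t_d$, so by \eqref{eq:small} the only base that can be critical along the segment is $K$. Let $s\in\T(K)$ be a sink for $\mu_0$, so that $gs$ is a sink for $g\mu_0$. Using \eqref{eq:letter} we get
$$\chi_0(g)=[s,gs]=[s,p_0]\,[p_0,gp_0]\,[gp_0,gs]=[s,p_0]\,a_i\,[s,p_0]^{-1}.$$
The word $[s,p_0]$ does not depend on $i$. So a conjugate $\chi$ of $\chi_0$ has all the required properties. With Lemma \ref{lem:sigma}, this proves Theorem \ref{thm:main}.\qed

\section{Examples}\label{sec:ex}

\subsection{The case of $\SL_2$}

On the quadric $x_1x_4-x_2x_3=1$ we take $f=t_1=x_1$, $x=x_2$ and $y=x_3$. For $M$ large and invertible in $\kk$, formulas \eqref{eq:comm} give an automorphism that fixes $x_1$ and is not a product of elements of algebraic subgroups. By contrast, the tame group and the wild exponentials of \cite{LV} all lie in the kernel of $\chi$.

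\subsection{Other varieties}

Let $X$ be a connected linear algebraic group, for instance $\PSL_2$, with maximal torus $T$. Its big cell is the product of $T$ and an affine space, and is a principal open subset because the Picard group of $X$ is finite. So Theorem \ref{thm:main} applies unless the variety $X$ is $T$, $T\times\Af^1$ or $\Af^2$.

It also applies to the hypersurfaces $uv=Q(z_1,\dots,z_m)$ with $Q\ne0$ and $m\ge2$, and to $Y\times\Af^2$ for every irreducible affine variety $Y$ of positive dimension.

In characteristic zero, any two commuting locally nilpotent derivations $\partial_1,\partial_2$ that are linearly independent over $\kk(X)$ give a plane cylinder. Indeed, choose $x$ with $0\ne\partial_1x\in\ker\partial_1$, and apply to it a power of $\partial_2$ so that moreover $\partial_1x\in\ker\partial_2$. Then choose $y\in\ker\partial_1$ with $0\ne\partial_2y\in\ker\partial_2$, and put $f=\partial_1x\cdot\partial_2y$. The field $K$ is the field of common invariants.

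\subsection{The case of $\Af^n$}

With the standard cylinder, Theorem \ref{thm:main} applies to $\Af^n$ for all $n\ge3$, in any characteristic. To prove Theorem \ref{thm:An} we need a more twisted cylinder. We assume that $\kk$ has characteristic zero, and we use two known results.

\begin{itemize}
\item There are irreducible homogeneous polynomials $H_j\in\kk[x_1,x_2,x_3]$, of degrees $1,2,5,13,\dots$ (every other Fibonacci number), such that $\kk[H_j,H_{j+1}]$ is the kernel of a homogeneous locally nilpotent derivation $\Delta_j$. These are the derivations of Fibonacci type of \cite[Chapter 5]{Fr}.
\item If the locally nilpotent derivations of an affine variety $Y$ of dimension at least $2$ span the general tangent space, then the group generated by the additive group actions has an open orbit, on which it is $m$-transitive for all $m$ \cite[\S\S1--2]{AFKKZ}.
\end{itemize}

\begin{lem}\label{lem:twist}
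For $n\ge4$ and $D\ge1$, there is a plane cylinder in $\Af^n$ such that $u-u(0)$ vanishes to order greater than $D$ at the origin, for every $u\in R$.
\end{lem}

\begin{proof}
Take $H=H_j$ of degree greater than $D$. Let $W=\{H\ne0\}\subset\Af^n$, and let $Y$ be the quotient of $W$ by the homotheties. Consecutive degrees are coprime, so after multiplication by suitable elements of their kernels in $\kk[W]$, the derivations $\Delta_{j-1}$ and $\Delta_j$ have degree $0$. Together with the $x_1\partial/\partial x_i$, $i\ge4$, they give $n-1$ independent locally nilpotent derivations of degree $0$ that kill $H$. So the second result above applies to $Y$.

An additive group action on $Y$ lifts to the finite \'etale cover $\{H=1\}$, where it commutes with the Galois group. It then extends to $W$ by homogeneity. So any product of elements of such actions is induced by an automorphism of $W$ that preserves $H$ and commutes with the homotheties.

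The derivations $\Delta_j$ and $\partial/\partial x_4$ define a plane cylinder $W_0\subset W$, whose base is stable under the homotheties. Choose a fiber $\Pi\simeq\Af^2$ of this cylinder whose image in $Y$ meets the open orbit. It lies in a level set $\Sigma=\{H=c\}$, which is finite over $Y$, and is irreducible of degree greater than $D$.

For $m$ large, the $m$-tuples of points of $\Sigma$ lying on a hypersurface of degree at most $D$ form a proper closed subset of $\Sigma^m$. Its image in $Y^m$ is again a proper closed subset. By $m$-transitivity, there is an automorphism $\alpha$ of $W$ as above such that $\alpha(\Pi)$ lies on no hypersurface of degree at most $D$.

The open set $\alpha(W_0)$ is affine, hence principal in $\Af^n$, so it is a plane cylinder. Its base is stable under the homotheties, so its ring $R$ is graded. The elements of $R$ are constant on $\alpha(\Pi)$. Hence $R$ has no non-zero homogeneous element of degree between $1$ and $D$.
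\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:An}]
Apply Theorem \ref{thm:main} to the cylinder of Lemma \ref{lem:twist}. Let $u$ be a non-constant polynomial of degree at most $D$. At any point $a$, the polynomial $u-u(a)$ vanishes to order at most $D$. This property is invariant under automorphisms, so no translate of $u$ belongs to $R$. Thus $u$ lies in no base, and its stabilizer is contained in the kernel of $\chi$.
\end{proof}

\begin{thebibliography}{AFKKZ}

\bibitem[AFKKZ]{AFKKZ} I. Arzhantsev, H. Flenner, S. Kaliman, F. Kutzschebauch and M. Zaidenberg, \emph{Flexible varieties and automorphism groups}, Duke Math. J. 162 (2013).

\bibitem[BC]{BC} S. Boucksom and H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem[BEW]{BEW} J. Berson, A. van den Essen and D. Wright, \emph{Stable tameness of two-dimensional polynomial automorphisms over a regular ring}, Adv. Math. 230 (2012).

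\bibitem[BFL]{BFL} C. Bisi, J.-P. Furter and S. Lamy, \emph{The tame automorphism group of an affine quadric threefold acting on a square complex}, J. \'Ec. polytech. Math. 1 (2014).

\bibitem[BLZ]{BLZ} J. Blanc, S. Lamy and S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021).

\bibitem[BSY]{BSY} J. Blanc, J. Schneider and E. Yasinsky, \emph{Birational maps of Severi--Brauer surfaces, with applications to Cremona groups of higher rank}, arXiv:2211.17123.

\bibitem[vdE]{vdE} A. van den Essen, \emph{Polynomial automorphisms and the Jacobian conjecture}, Progr. Math. 190, Birkh\"auser, 2000.

\bibitem[Fr]{Fr} G. Freudenburg, \emph{Algebraic theory of locally nilpotent derivations}, 2nd ed., Springer, 2017.

\bibitem[FK]{FK} J.-P. Furter and H. Kraft, \emph{On the geometry of the automorphism groups of affine varieties}, arXiv:1809.04175.

\bibitem[Ku]{Ku} S. Kuroda, \emph{Nagata's conjecture on a polynomial automorphism in positive characteristic}, arXiv:2609.14611.

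\bibitem[LP]{LP} S. Lamy and P. Przytycki, \emph{Acylindrical hyperbolicity of the three-dimensional tame automorphism group}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[LS]{LS} H.-Y. Lin and E. Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. 199 (2024).

\bibitem[LV]{LV} S. Lamy and S. V\'en\'ereau, \emph{The tame and the wild automorphisms of an affine quadric threefold}, J. Math. Soc. Japan 65 (2013).

\bibitem[Pe]{Pe} A. Perepechko, \emph{Neutral components of automorphism groups of (semi)rigid affine varieties}, arXiv:2609.10401.

\bibitem[SU]{SU} I. Shestakov and U. Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. 17 (2004).

\bibitem[WN]{WN} D. Witt Nystr\"om, \emph{Transforming metrics on a line bundle to the Okounkov body}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\end{thebibliography}

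\end{document}
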